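\documentclass[a4paper,reqno,oneside,12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm{red}}
\newcommand{\bl}{\mathrm{blue}}

\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}
\setlist{itemsep=2pt,parsep=1pt,topsep=3pt}

\title{The chromatic profile of a graph can be uncomputable}
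\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s and Simonovits asked which relative minimum degree forces an $\cH$-free graph to be $c$-colourable. We prove that the numbers occurring as the answer for a finite family~$\cH$ are exactly the lower semicomputable reals in $[0,1]$. Uncomputable values occur for every $c\ge3$, but not for $c=2$. Moreover, for $c\ge5$ and large host graphs, every lower semicomputable real in $[\frac14,\frac12]$ is obtained by forbidding a single $3$-chromatic graph.
\end{abstract}

\maketitle

\section{Introduction}

Many asymptotic questions about dense graphs with forbidden subgraphs have answers that can be read off from the forbidden graphs. The model example is the Erd\H{o}s--Stone--Simonovits theorem, by which the largest possible edge density depends only on chromatic numbers. In 1973, Erd\H{o}s and Simonovits~\cite{ES} raised a finer question: how large can the minimum degree be if the graph is also required to have chromatic number greater than~$c$? Call a graph \emph{$\cH$-free} if it has no subgraph isomorphic to a member of the family~$\cH$. The \emph{chromatic profile} of~$\cH$ is the function of the integer $c\ge2$ given by
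\[
\delta_\chi(\cH,c)=\inf\big\{\alpha\in[0,1]:\ \chi(G)\le c\text{ for all $\cH$-free $G$ with }\delta(G)\ge\alpha|V(G)|\big\}.
\]
We write $\delta^*_\chi(\cH,c)$ for the variant in which only sufficiently large graphs~$G$ are considered. The two agree when $\cH$-freeness is preserved by blow-ups, as it is for cliques and for $\cC_{2k-1}=\{C_3,C_5,\dots,C_{2k-1}\}$. For a general single graph~$H$ the meaningful quantity is $\delta_\chi^*(H,c)=\delta^*_\chi(\{H\},c)$, since otherwise the clique on $|V(H)|-1$ vertices interferes.

The profile is known in few cases. For the triangle it equals $\frac25$ at $c=2$, $\frac{10}{29}$ at $c=3$, and $\frac13$ from then on, by work of Andr\'asfai, Erd\H{o}s and S\'os~\cite{AES}, H\"aggkvist~\cite{Hag}, Jin~\cite{Jin}, and Brandt and Thomass\'e~\cite{BT}. Goddard and Lyle~\cite{GL} and Nikiforov~\cite{Nik} extended this to all cliques. For odd cycles, Thomassen~\cite{Tho} proved $\delta^*_\chi(C_5,c)\le\frac6c$, and B\"ottcher, Frankl, Mergoni Cecchelli, Parczyk and Skokan~\cite{BFMPS} proved $\delta_\chi(\cC_{2k-1},3)\le\frac1{(2+\eps)k}$ for some $\eps>0$ and all large~$k$. Yan, Peng and Yuan~\cite{YPY} showed that $\delta^*_\chi(C_{2k+1},c)=\frac1{2c+2}$ for $c\ge3$ and $k\ge3c+4$, and further bounds are due to Wang, Wang and Xu~\cite{WWX}.

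Two general results suggest that a complete answer might nevertheless exist. Allen, B\"ottcher, Griffiths, Kohayakawa and Morris~\cite{ABGKM} determined, for every graph~$H$, the limit of the profile as $c\to\infty$, which is called the \emph{chromatic threshold}. It takes only three values for each $\chi(H)\ge3$. At the other end of the profile, Ning, Wang and Xue~\cite{NWX} recently determined $\delta^*_\chi(H,2)$ for every $3$-chromatic~$H$, and found that it takes only eight values. To determine the whole profile of every graph is Problem~45 in~\cite{ABGKM}. Erd\H{o}s and Simonovits themselves thought the general problem `too complicated', an assessment that is repeated in~\cite{BFMPS}.

In this paper we prove that they were right, in a precise sense. A real number is \emph{lower semicomputable} if it is the supremum of a computable sequence of rationals, and \emph{computable} if some algorithm approximates it to any requested accuracy. All computable numbers, such as $\sqrt2-1$ or $1/\pi$, are lower semicomputable. So is the uncomputable number $\sum 4^{-i-1}$, where the sum is over all $i\ge1$ for which the $i$-th Turing machine halts.

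\begin{theorem}\label{thm:single}
Let $c\ge5$.
\begin{enumerate}[label={\rm(\alph*)}]
\item For every lower semicomputable $\alpha\in[\frac14,\frac12]$ there are $3$-chromatic graphs~$H$, of arbitrarily large odd girth, with $\delta^*_\chi(H,c)=\alpha$.
\item Given a Turing machine, one can compute a $3$-chromatic graph~$H$ such that $\delta^*_\chi(H,c)=\frac12$ if the machine halts, and $\delta^*_\chi(H,c)\le\frac14$ otherwise.
\end{enumerate}
\end{theorem}

Thus no algorithm determines the chromatic profile of a given graph, even up to an error of~$\frac1{10}$. In particular, there is no effective classification like those in~\cite{ABGKM,NWX}. To our knowledge, not even an irrational value was known before. For finite families we can say exactly which values occur.

\begin{theorem}\label{thm:family}
The numbers $\delta_\chi(\cH,c)$ with $\cH$ finite and $c\ge2$ are exactly the lower semicomputable reals in $[0,1]$. Moreover, suppose that $\alpha$ is lower semicomputable and that
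\begin{enumerate}[label={\rm(\alph*)}]
\item $c\ge s+2$ and $\frac{s-2}{s-1}<\alpha<\frac{s-1}{s}$ for some integer $s\ge2$, or
\item $c=3$ and $0<\alpha<\frac18$.
\end{enumerate}
Then there is a finite family $\cH$ of non-bipartite graphs with $\delta_\chi(\cH,c)=\delta^*_\chi(\cH,c)=\alpha$.
\end{theorem}

Hence uncomputable values occur for every $c\ge3$. This range of~$c$ is best possible.

\begin{proposition}\label{prop:two}
There is an algorithm that, given a finite family $\cH$ and a rational $\eps>0$, computes $\delta_\chi(\cH,2)$ up to an error of~$\eps$.
\end{proposition}

Undecidability has appeared in extremal combinatorics before. Hatami and Norine~\cite{HN} proved it for inequalities between homomorphism densities, and Li and Liu~\cite{LL} recently encoded the halting problem in hypergraph Tur\'an problems. The Tur\'an density of a finite family of hypergraphs, however, can always be approximated, from above by finite Tur\'an numbers and from below by blow-ups. The form of Theorem~\ref{thm:family} is modelled on the description, by Hochman and Meyerovitch~\cite{HM}, of the entropies of multidimensional shifts of finite type.

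Our forbidden graphs are very large, and our results do not bear on specific profiles such as that of $\cC_{2k-1}$. For a single forbidden graph they also leave two values of~$c$ open.

\begin{question}
Is $\delta^*_\chi(H,3)$ rational for every graph~$H$? Is there a graph~$H$ for which $\delta^*_\chi(H,4)$ is uncomputable?
\end{question}

Our constructions depend on the fact that copies of forbidden graphs are injective. This motivates a second question.

\begin{question}
Is $\delta_\chi(\cH,c)$ computable whenever $\cH$ is finite and $\cH$-freeness is preserved by blow-ups?
\end{question}

\subsection*{Organisation}
In Section~\ref{sec:overview} we fix notation, explain our approach and state three lemmas. In Section~\ref{sec:proof} we derive the results above from them. Section~\ref{sec:systems} constructs the set systems that produce the desired values, and Section~\ref{sec:tapes} shows how two paths can be made to simulate a computation. The main technical lemma (Lemma~\ref{lem:main}) is proved in Section~\ref{sec:main}.

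\section{Notation and overview of the proof}\label{sec:overview}

\subsection*{Notation}
A \emph{system} of \emph{order}~$m\ge1$ is a family $\cE$ of subsets of $[m]=\{1,\dots,m\}$, each of size at least~$2$. We write $v(\cE)=m$. It has \emph{width at most $W$} if $\max E-\min E\le W$ for all $E\in\cE$. In this case each element lies in at most $4^W$ members. A subset of $[m]$ is \emph{independent} if it contains no member of~$\cE$. We let $\lambda(\cE)$ be the largest $\lambda$ for which some random independent set contains each element of $[m]$ with probability at least~$\lambda$. This is the value of a linear programme, and hence a rational number in $(0,1]$ that can be computed from~$\cE$.

A \emph{catalogue} is a recursively enumerable collection $\cL$ of systems of width at most some~$W$. As the input of an algorithm, it is given by $W$ and a Turing machine that accepts exactly its members. We put $\lambda(\cL)=\sup_{\cE\in\cL}\lambda(\cE)$, and $\lambda(\emptyset)=0$.

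By a \emph{structure} we mean a graph, a digraph or an $r$-uniform hypergraph (an \emph{$r$-graph}), possibly with labels from a fixed finite set on its vertices or edges. An \emph{embedding} is an injective map that preserves edges, directions and labels. It need not preserve non-edges. A colouring of an $r$-graph is proper if no edge is monochromatic.

\subsection*{Overview of the proof}
Our extremal graphs have the same shape as Hajnal's construction in~\cite{ES}. We start with a large complete bipartite graph, put a small graph $\Gamma$ with $\chi(\Gamma)>q=c-1$ into one side, and join each vertex of $\Gamma$ to a part of the other side. The forbidden graphs prevent certain subsets of $V(\Gamma)$ from having common neighbours there. If these subsets form the system~$\cE$, then the best relative minimum degree we can reach is $\lambda(\cE)/(1+\lambda(\cE))$. Our first lemma provides suitable systems.

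\begin{lemma}\label{lem:systems}
For every lower semicomputable $\beta\in(0,1)$ there is a catalogue $\cL$ with $\lambda(\cL)=\beta$ such that $\lambda(\cE)<\beta-v(\cE)^{-1/2}$ for all $\cE\in\cL$.
\end{lemma}

We now want to force $\Gamma$ to contain a computation certifying that $\cE\in\cL$. The difficulty is that forbidden subgraphs cannot force anything to be present. Every part of the computation must therefore be needed for $\chi(\Gamma)>q$, and all other reasons for $\chi(\Gamma)>q$ must be excluded. The following definition describes what we are able to prescribe.

\begin{definition}
A \emph{test} is a pair $(F,T)$, where $F$ is a structure and $\emptyset\ne T\subseteq V(F)$. Fix a set $\cT$ of tests. The \emph{constraints} of a structure $X$ are the sets $\phi(T)$, where $(F,T)\in\cT$ and $\phi$ embeds $F$ in~$X$. We call $X$ \emph{feasible} if no constraint is a singleton. To \emph{forbid} $F$ means to include a test $(F,\{v\})$ in~$\cT$.

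Let $\cE$ be a system of order~$m$. We say that $X$ \emph{carries} $\cE$ if there is an injection $\iota\colon[m]\to V(X)$ such that $\iota(E)$ is a constraint for each $E\in\cE$. We say that $\cE$ \emph{governs} $X$ if there is an injection $\iota\colon[m]\to V(X)$ such that each constraint contains $\iota(E)$ for some $E\in\cE$.
\end{definition}

Substructures of feasible structures are feasible, and so is every structure that is governed by a system.

\begin{lemma}[Main technical lemma]\label{lem:main}
Given $q\ge3$ and a catalogue~$\cL$, one can compute an integer $\Delta$ and a finite set $\cT$ of tests on unlabelled graphs with the following properties.
\begin{enumerate}[label={\rm(M\arabic*)}]
\item\label{M1} Every feasible graph $\Gamma$ with $\chi(\Gamma)>q$ carries a member of~$\cL$.
\item\label{M2} Every member of $\cL$ governs a graph $\Gamma$ with $\chi(\Gamma)>q$ that contains a copy of $K_q$ disjoint from the image of~$\iota$.
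\item\label{M3} The star $K_{1,\Delta+1}$ is forbidden, and no test has an isolated vertex.
\item\label{M4} If $q\ge4$, then for each $(F,T)\in\cT$ the graph $F$ has a bipartition with $T$ inside one class.
\end{enumerate}
\end{lemma}

Property~\ref{M4} allows us to merge all tests into one graph~$H$. We arrange them around an odd cycle in such a way that a copy of $H$ in a nearly bipartite graph must place one of the tests inside a side, but is free to choose which one.

\subsection*{Strategy for Lemma~\ref{lem:main}}
We first treat a setting in which connectivity plays the role of non-colourability. Let $\Sigma$ be a finite set of labels, each of \emph{kind} $a$ or~$b$. Some labels of kind~$a$ are \emph{start} labels and some of kind~$b$ are \emph{end} labels, and we use the same words for vertices with these labels. A \emph{tape} is a loopless digraph with vertex labels from~$\Sigma$ and with red and blue arcs, where arcs of different colours may be parallel. It is \emph{complete} if, in each colour, there is a directed path from a start vertex to an end vertex.

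\begin{lemma}\label{lem:tapes}
Given a catalogue~$\cL$, one can compute $\Sigma$ and a finite set of tests on tapes with the following properties.
\begin{enumerate}[label={\rm(T\arabic*)}]
\item\label{T1} Every feasible complete tape carries a member of~$\cL$.
\item\label{T2} Every member of $\cL$ governs a tape that is the union of a red and a blue directed path. Both paths lead from the only start vertex to the only end vertex, and kinds alternate along both.
\end{enumerate}
In both cases the image of $\iota$ consists of vertices of kind~$a$.
\end{lemma}

To obtain Lemma~\ref{lem:main} we pass from tapes to labelled oriented graphs, then to unlabelled $r$-graphs, and finally to graphs with bipartite tests. The case $c=3$ of Theorem~\ref{thm:family} is deduced from Lemma~\ref{lem:tapes} directly.

\section{Proofs of the main results}\label{sec:proof}

\subsection*{The extremal construction}
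Let $s\ge2$, let $q$, $\cL$ and $\cT$ be as in Lemma~\ref{lem:main}, and let $\cE\in\cL$ have order~$m$. Put $\lambda=\lambda(\cE)$, and take $\Gamma$, $\iota$ and a $q$-clique $K$ from~\ref{M2}. For large $n$ we define an $n$-vertex graph $G_s(\cE,n)$ with classes $V_1,\dots,V_s$, where
\[
|V_1|=\frac{\lambda n}{s-1+\lambda}+O(1)\qquad\text{and}\qquad |V_i|=\frac{n}{s-1+\lambda}+O(1)\quad\text{for }i\ge2 .
\]
The class $V_1$ induces $\Gamma$ together with isolated vertices, and the other classes are independent. All edges between different classes are present, except for those between $V_2$ and $\iota([m])$. Each vertex of $V_2$ is joined to $\iota(X)$ for one independent set $X$ of~$\cE$. We choose these sets so that every singleton is used, and so that their frequencies follow an optimal distribution for $\lambda(\cE)$ up to $O(1)$ vertices. Then $G=G_s(\cE,n)$ has the following properties.
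\begin{enumerate}[label={\rm(C\arabic*)}]
\item\label{C1} $\delta(G)\ge\frac{s-2+\lambda}{s-1+\lambda}\,n-O(1)$.
\item\label{C2} $G[V_1]$ is feasible, and none of its constraints has a common neighbour in~$V_2$.
\item\label{C3} $\chi(G)>q+s-1$.
\end{enumerate}
The first is immediate. The second holds because, by~\ref{M3}, the constraints of $G[V_1]$ are those of~$\Gamma$. For the third we use an idea of Zykov~\cite{Zyk}. In a colouring with $q+s-1$ colours, at most $q+1$ colours appear on $V_1\cup V_2$, and $\Gamma$ uses all of them. So all of them appear on $K\cup\{v\}$ for some $v\in V(\Gamma)$. But this set has a common neighbour in~$V_2$.

\subsection*{One forbidden graph}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Given a catalogue $\cL$ with $\beta=\lambda(\cL)$, we shall compute a $3$-chromatic graph $H$, of odd girth as large as we like, such that
\begin{equation}\label{eq:single}
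\frac{\beta}{1+\beta}\le\delta^*_\chi(H,c)\le\max\Big\{\frac14,\frac{\beta}{1+\beta}\Big\}.
\end{equation}
For $\alpha<\frac12$, part~(a) then follows from Lemma~\ref{lem:systems} with $\beta=\alpha/(1-\alpha)$. For~(b), let $\cL$ consist of the system of order~$1$ if the machine halts, and be empty otherwise. Then $\beta=1$ or $\beta=0$, respectively. This also covers $\alpha=\frac12$ in~(a).

Apply Lemma~\ref{lem:main} with $q=c-1\ge4$, and put $t=2\Delta+1$. List the tests, with repetitions, as $(F_i,T_i)$ for $1\le i<p$, where $p\ge7$ is odd. Let $(X_i,Y_i)$ be a bipartition of $F_i$ with $T_i\subseteq X_i$. Let $F_0$ consist of two disjoint edges $xy$ and $x'y'$. An \emph{arm of length $\ell$} from a set $U_0$, its \emph{root}, to a set $U_\ell$ consists of new $t$-sets $U_1,\dots,U_{\ell-1}$ and all edges between $U_{j-1}$ and $U_j$ for $j\in[\ell]$.

To build~$H$, take the disjoint union of $F_0,\dots,F_{p-1}$ and of independent $t$-sets $Z_0,\dots,Z_{p-1}$, with indices modulo~$p$, and add the following arms.
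\begin{itemize}
\item For $i\ge1$, arms of length $10$ from $T_i$ to $Z_i$, from each single vertex of $X_i$ to $Z_i$, and from each single vertex of $Y_i$ to $Z_{i+1}$.
\item Arms of length $10$ from $x$ to $Z_0$ and from $y$ to $Z_1$, and arms of length $11$ from $x'$ to $Z_0$ and from $y'$ to $Z_1$.
\end{itemize}
The \emph{$i$-th piece} of $H$ consists of $F_i$, its arms, $Z_i$ and $Z_{i+1}$. It is connected and bipartite, with $Z_i$ in one class and $Z_{i+1}$ in the other. Hence $H$ is not bipartite and has a homomorphism to~$C_p$. So $\chi(H)=3$, and $H$ has odd girth at least~$p$.

By~\ref{C1} and~\ref{C3}, the next claim gives the lower bound in~\eqref{eq:single}.

\begin{claim}
For $\cE\in\cL$ the graph $G_2(\cE,n)$ is $H$-free.
\end{claim}
\begin{claimproof}
Consider a copy of~$H$. Every vertex has at most $\Delta$ neighbours in its own class. So, of two completely joined $t$-sets, one lies in $V_1$ and the other in~$V_2$. Consequently the two ends of an arm lie in the same class if its length is even, and in opposite classes otherwise. As $p$ is odd, some $Z_i$ and $Z_{i+1}$ lie in the same class. If $i=0$, then both classes contain an edge, which is false. If $i\ge1$, then $F_i$ lies in one class, which must be $V_1$, and $T_i$ has a common neighbour in~$V_2$. This contradicts~\ref{C2}.
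\end{claimproof}

For the upper bound, fix $\alpha<1$ larger than the right-hand side of~\eqref{eq:single}. Choose $0<\eta<\frac18$ with
\begin{equation}\label{eq:eta}
\alpha-3\eta>\tfrac14\qquad\text{and}\qquad\alpha-(4^W+2)\eta>\beta(1-\alpha).
\end{equation}
Let $\eps<\eta$ be sufficiently small in terms of $\eta$ and~$H$, and let $n$ be large. Suppose for a contradiction that $G$ is an $H$-free graph on $n$ vertices with $\delta(G)\ge\alpha n$ and $\chi(G)>c$.

We apply the degree form of Szemer\'edi's regularity lemma~\cite{KS}. It gives a partition of all but at most $\eps n$ vertices into a bounded number of clusters of equal size, and a spanning subgraph $G'$ in which each vertex has lost at most $(\eta+\eps)n$ edges. In $G'$ the clusters are independent, and each pair of them is $\eps$-regular with density $0$ or at least~$\eta$. Let $R$ be the graph on the clusters formed by the pairs of positive density. Each vertex has more than $n/4$ neighbours in $G'$ that lie in clusters, and so $\delta(R)>|V(R)|/4$. We use the following standard form of the embedding lemma (see~\cite{KS}).
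\begin{enumerate}[label={\rm(E)}]
\item\label{E} Let $\psi$ be a homomorphism from a subgraph $H'$ of $H$ to~$R$. For each $w\in V(H')$ let $C_w\subseteq\psi(w)$ satisfy $|C_w|\ge\eta|\psi(w)|$. Then there is an embedding of $H'$ in $G$ that maps each $w$ into $C_w$ and avoids any prescribed set of at most $|V(H)|$ vertices.
\end{enumerate}
By~\ref{E}, $R$ has no odd cycle of length at most~$7$. Each vertex of $R$ would have at most two neighbours on a shortest odd cycle, which therefore would have length less than~$8$. So $R$ is bipartite. Each component contains more than half of the clusters, so $R$ is connected. It has diameter at most~$8$, since no four vertices have disjoint neighbourhoods.

Let $A_0$ and $B_0$ be the unions of the clusters on the two sides of~$R$. Let $A$ be the set of vertices with at least $\eta n$ neighbours in~$B_0$, and $B$ the set of those with at least $\eta n$ neighbours in~$A_0$. Then $A\cup B=V(G)$, $A_0\subseteq A$ and $B_0\subseteq B$.

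\begin{claim}\label{cl:embed}
Every constraint of $G[B]$ has fewer than $\eta n$ common neighbours in~$A_0$, and symmetrically for $G[A]$ and~$B_0$. There are no two disjoint edges with one inside $A$ and the other inside~$B$.
\end{claim}
\begin{claimproof}
If not, then up to symmetry $G$ contains a copy of some $F_i$, $i\ge0$, in which the root of each arm of length $10$ has at least $\eta n$ common neighbours in~$A_0$, and the root of each arm of length $11$ has at least $\eta n$ neighbours in~$B_0$. We define a homomorphism from $H-V(F_i)$ to~$R$. Fix a cluster $V^*\subseteq B_0$ and map $Z_i\cup Z_{i+1}$ to it. For each arm of the $i$-th piece, map $U_1$ to a cluster on the side just specified in which the common neighbours of the root make up a proportion of at least~$\eta$. Map the rest of the arm along a walk of length $9$ or~$10$ to~$V^*$. Such a walk exists because its length has the correct parity and exceeds the diameter of~$R$.

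As $p-1$ is even, the other pieces together form a bipartite graph with $Z_i\cup Z_{i+1}$ in one class. We map them to an edge of $R$ at~$V^*$. Now~\ref{E} embeds $H-V(F_i)$, avoiding the copy of~$F_i$, so that each $U_1$ of the $i$-th piece lies in the common neighbourhood of its root. This gives a copy of~$H$.
\end{claimproof}

By Claim~\ref{cl:embed} and the definition of $A$ and~$B$, both $G[A]$ and $G[B]$ are feasible, and hence have maximum degree at most~$\Delta$. Since a vertex of $A$ has at least $\eta n$ neighbours in~$B$, the sets $A$ and $B$ are disjoint. So one of them, say~$A$, is independent. It follows that $|A_0|\le(1-\alpha)n$ and $\chi(G[B])>q$. By~\ref{M1}, $G[B]$ carries some $\cE\in\cL$ through an injection~$\iota$.

Pick $u\in A_0$ uniformly at random, take the set of all $j$ for which $\iota(j)$ is adjacent to~$u$, and remove the union of all members of $\cE$ contained in it. The result is independent in~$\cE$. Each $\iota(j)$ has at least $\alpha n-\eps n-\Delta\ge(\alpha-2\eta)n$ neighbours in~$A_0$, and by Claim~\ref{cl:embed} at most $4^W\eta n$ of them cause the removal of~$j$. Hence
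\[
\beta\ge\lambda(\cE)\ge\frac{\alpha-(4^W+2)\eta}{1-\alpha},
\]
which contradicts~\eqref{eq:eta}.
\end{proof}

\subsection*{Finite families}
With a family at our disposal we can prescribe a vertex partition directly. Let $P$ be either the clique $K_s$, in which case we put $\theta=\frac{s-2}{s-1}$, or a perfect matching, in which case we put $\theta=0$. Fix a finite list of graphs with vertex labels from $V(P)$. Call a labelling of a graph \emph{valid} if no member of the list embeds in it. We assume that in a valid labelling each vertex has at most $\Delta$ neighbours whose label is not adjacent in $P$ to its own.

\begin{lemma}\label{lem:local}
For every $\alpha>\theta$ there is an $M$ such that the following holds. If $\delta(G)\ge\alpha|V(G)|$ and every subgraph of $G$ on at most $M$ vertices has a valid labelling, then so does~$G$.
\end{lemma}
\begin{proof}
Choose $\eta>0$ with $\alpha'=\alpha-2\eta>\theta$, and let $m$ be a large constant. We may assume that $n=|V(G)|$ is much larger than~$m$. Say that an $m$-set $S$ \emph{anchors} a vertex $v$ if each vertex of $S\cup\{v\}$ has at least $\alpha'm$ neighbours in~$S$. In this case a valid labelling of $G[S]$ has at most one valid extension to $S\cup\{v\}$. Indeed, if $P$ is a matching, then the label of $v$ is the partner of the most frequent label on $N(v)\cap S$. If $P=K_s$, then each label appears at most $(1-\alpha')m+\Delta$ times on~$S$. So if two labels were possible for~$v$, then
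\[
|N(v)\cap S|\le2\Delta+(s-2)\big((1-\alpha')m+\Delta\big)<\alpha'm .
\]

By the inequalities of Chernoff and Markov, applied to a random $m$-set, some $S$ anchors all vertices of a set $U$ with $|U|\ge(1-\eta)n$. Every vertex has at least $(\alpha-\eta)|U|$ neighbours in~$U$. So, by another random choice, each $v\in V(G)$ is anchored by some $S_v\subseteq U$. Thus a labelling of $S$ has at most one valid extension to $Y_v=S\cup S_v\cup\{v\}$.

Suppose that $G$ has no valid labelling. We claim that each labelling $\phi$ of $S$ fails to extend validly to some set of bounded size. This is clear if it does not extend to some~$Y_v$. Otherwise, give each vertex $v$ the label it has in the extension to~$Y_v$. The resulting labelling of $G$ contains a copy $F$ of a graph from the list, and then $\phi$ does not extend to $\bigcup_{v\in V(F)}Y_v$. The union of these sets over all $\phi$ has bounded size and no valid labelling.
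\end{proof}

\begin{lemma}\label{lem:family}
Let $\alpha>\theta$ and $\mu>0$. Suppose that all bipartite graphs have valid labellings, and that the following hold.
\begin{enumerate}[label={\rm(F\arabic*)}]
\item\label{F1} If an $n$-vertex graph $G$ has a valid labelling and an $m$-vertex subgraph that is not $c$-colourable, then $\delta(G)\le(\alpha-\mu m^{-1/2})n+\Delta$.
\item\label{F2} For every $\eps>0$ and all large $n$, some $n$-vertex graph $G$ with a valid labelling has $\chi(G)>c$ and $\delta(G)\ge(\alpha-\eps)n$.
\end{enumerate}
Then $\delta_\chi(\cH,c)=\delta^*_\chi(\cH,c)=\alpha$ for a finite family $\cH$ of non-bipartite graphs.
\end{lemma}
\begin{proof}
Take $M\ge(\Delta/\mu)^2$ as in Lemma~\ref{lem:local}. Let $\cH$ consist of all graphs on at most $M$ vertices that have no valid labelling or are not $c$-colourable. An $\cH$-free graph $G$ on $n$ vertices with $\chi(G)>c$ and $\delta(G)\ge\alpha n$ would have a valid labelling and satisfy $n>M$. This contradicts~\ref{F1} with $m=n$. Conversely, if $\eps<\mu M^{-1/2}$ and $n$ is large, then~\ref{F1} shows that the graphs in~\ref{F2} are $\cH$-free.
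\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}, apart from case~{\rm(b)}]
In case~(a), let $g(x)=\frac{s-2+x}{s-1+x}$. Then $\beta=g^{-1}(\alpha)\in(0,1)$ is lower semicomputable. Take $\cL$ from Lemma~\ref{lem:systems} and apply Lemma~\ref{lem:main} with $q=c-s+1\ge3$. Let $P=K_s$, and call a labelling with classes $V_1,\dots,V_s$ valid if $V_2,\dots,V_s$ are independent and~\ref{C2} holds. These conditions are described by a finite list of labelled graphs, and every bipartition is valid. The graphs $G_s(\cE,n)$ give~\ref{F2}.

For~\ref{F1}, the part of the given subgraph inside $V_1$ is feasible and not $q$-colourable. So it carries some $\cE\in\cL$ of order at most~$m$, and $\lambda=\lambda(\cE)<\beta-m^{-1/2}$. The neighbourhood of each vertex of $V_2$ defines an independent set of~$\cE$. Hence some vertex of $V_1$ has at most $\lambda|V_2|$ neighbours in~$V_2$. Since $|V_i|\le n-\delta(G)$ for $i\ge2$, we get
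\[
\delta(G)\le\Delta+(s-2+\lambda)\big(n-\delta(G)\big),
\]
and so $\delta(G)\le g(\lambda)n+\Delta$. As $g'\ge s^{-2}$ on $[0,1]$, this gives~\ref{F1} with $\mu=s^{-2}$, and Lemma~\ref{lem:family} completes case~(a).

We turn to the first assertion. The number $\delta_\chi(\cH,c)$ is the supremum of $0$ and the ratios $\delta(G)/|V(G)|$ of all $\cH$-free graphs with $\chi(G)>c$, so it is lower semicomputable. After case~(a) it remains to realise $1$ and the numbers $1-\frac1s$ with $s\ge1$. The families $\emptyset$ and $\{K_2\}$ give $1$ and~$0$, and $\delta_\chi(\{K_{s+1}\},2)=1-\frac1s$ for $s\ge3$ by Tur\'an's theorem. To obtain $\frac12$, take $c=3$ and forbid all graphs on at most seven vertices that are not subgraphs of the wheel with five spokes. This wheel is then the only $\cH$-free graph that is not $3$-colourable.
\end{proof}

\subsection*{Three colours}
With three colours, the dense part of our graphs leaves only two colours for each remaining vertex (compare~\cite{Edw}), so we cannot use a complicated graph~$\Gamma$. Instead, we let the dense part have two essentially different colourings. One is obstructed by a red path and the other by a blue path.

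\begin{proof}[Proof of Theorem~\ref{thm:family}, case~{\rm(b)}]
Let $g(x)=\frac{x}{1+7x}$ and $\beta=g^{-1}(\alpha)\in(0,1)$. Take $\cL$ from Lemma~\ref{lem:systems} and apply Lemma~\ref{lem:tapes}. Our labellings have eight classes $A_i,B_i$ with $i\in\{a,b,\rd,\bl\}$, and $P$ matches $A_i$ with~$B_i$. Edges between $A_i$ and $B_i$ are called \emph{dense}, and all others \emph{sparse}. Put $S=B_a\cup B_b$ and $B=S\cup B_\rd\cup B_\bl$. The letter $\kappa$ stands for red or blue.

Assign distinct positive odd numbers $\ell(\sigma,\sigma')$ to the ordered pairs of labels $\sigma,\sigma'\in\Sigma$ of different kinds. A \emph{$\kappa$-link} is a path in $G[B_\kappa]$ together with two distinct edges that join its first and its last vertex to~$S$. Suppose that the path has $\ell(\sigma,\sigma')$ vertices and that the link has one end in $B_a$ and one in~$B_b$. Then the link \emph{represents} an arc of colour $\kappa$ between its ends, with tail label $\sigma$ and head label~$\sigma'$, directed so that the end in $B_a$ receives the label of kind~$a$. We call a labelling valid if the following hold.
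\begin{enumerate}[label={\rm(V\arabic*)}]
\item\label{V1} Each vertex is in at most $\Delta=4$ sparse edges. Each sparse edge lies inside some $S\cup B_\kappa$, or joins $A_b$ to $B_a$, or joins two of the three sets $A_\rd$, $A_\bl$, $B_b$. A vertex of $B_b$ with a neighbour in $A_\rd\cup A_\bl$ has no neighbour in~$B$.
\item\label{V2} Each $G[B_\kappa]$ is a forest whose paths have at most $\max\ell$ vertices. Every link represents an arc, and all links ending at a vertex give it the same label. Each vertex is the tail of at most one $\kappa$-link and the head of at most one $\kappa$-link.
\item\label{V3} There is no edge inside $B_b$, and the ends of an edge inside $B_a$ have no other neighbour in~$B$. There is at most one edge $uv$ with $u\in B_a$ and $v\in B_b$. For this edge, each link at $u$ has $u$ as its tail with a start label, and each link at $v$ has $v$ as its head with an end label.
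\item\label{V4} The tape $\tau$ formed by the represented arcs is feasible, and none of its constraints has a common neighbour in~$A_a$.
\end{enumerate}
These conditions pass to subgraphs, and a violation is witnessed by a bounded number of vertices. So they are described by a finite list. A bipartite graph has a valid labelling that uses only $A_b$ and~$B_b$.

\begin{claim}\label{cl:complete}
If $G$ is validly labelled and $\chi(G)>3$, then $\tau$ is complete.
\end{claim}
\begin{claimproof}
Let $\{\kappa,\kappa'\}=\{\rd,\bl\}$ and suppose that $G[S\cup B_\kappa]$ is bipartite. Colour it with $1$ and~$2$, using $1$ on its isolated vertices. Give colour $3$ to $A_a\cup A_b\cup A_\kappa$ and colour $2$ to~$A_{\kappa'}$. In a component of the forest $G[B_{\kappa'}]$, any two vertices with neighbours in $S$ are at even distance, by~\ref{V2}. So we can colour this forest with $1$ and $3$ such that all these vertices get colour~$3$. By~\ref{V1} this is a proper colouring of~$G$, a contradiction.

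Hence $G[S\cup B_\kappa]$ contains an odd cycle. It consists of edges inside $S$ and of links, which have even length. By~\ref{V3} it consists of the edge $uv$ and a sequence of links, and by~\ref{V2} and~\ref{V3} these links represent a directed path from a start vertex to an end vertex.
\end{claimproof}

To verify~\ref{F1}, apply Claim~\ref{cl:complete} and~\ref{T1} to the given subgraph. We find that all four sets $B_i$ are non-empty, and that $\tau$ carries, inside~$B_a$, a system $\cE$ with $\lambda=\lambda(\cE)<\beta-m^{-1/2}$. If $\delta(G)>\Delta$, then by~\ref{V1} each of the eight classes has at least $\delta(G)-\Delta$ vertices. By~\ref{V4} we even have $\lambda|A_a|\ge\delta(G)-\Delta$. Thus, in any case, $n\ge(7+1/\lambda)(\delta(G)-\Delta)$, that is, $\delta(G)\le g(\lambda)n+\Delta$. As $g'\ge\frac1{64}$ on $[0,1]$, this gives~\ref{F1}.

For~\ref{F2}, let $\cE\in\cL$ and $\lambda=\lambda(\cE)$, and take the tape from~\ref{T2}. Put its vertices into $B_a$ and $B_b$ according to their kinds, replace its arcs by internally disjoint links, and join the start vertex to the end vertex. Add an edge $K$ on two new vertices of~$B_a$. Add further vertices until $|A_a|=g(\lambda)n/\lambda+O(1)$ and the other seven classes have size $g(\lambda)n+O(1)$. Include all dense edges, except that those between $A_a$ and the image of $\iota$ are chosen as in the extremal construction. Finally, pick $u_b\in A_b$, $u_\rd\in A_\rd$, $u_\bl\in A_\bl$, and a vertex $w\in B_b$ outside the tape. Join $u_b$ to both ends of~$K$, and add the triangle $wu_\rd u_\bl$. This labelling is valid, and the minimum degree is at least $g(\lambda)n-O(1)$.

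Suppose there is a $3$-colouring, say with colours $1$ and $2$ on~$K$. For each $v\in B_a$ the set $K\cup\{v\}$ has a common neighbour, so colour $3$ does not appear on~$B_a$. As $u_b$ has colour~$3$, this colour does not appear on $B_b$ either. Because of the triangle, some $u_\kappa$ has colour~$3$. But then colour $3$ is absent from $S\cup B_\kappa$, which contains an odd cycle. This proves~\ref{F2}, and Lemma~\ref{lem:family} completes the proof.
\end{proof}

\subsection*{Two colours}
\begin{proof}[Proof of Proposition~\ref{prop:two}]
Let $G$ be a non-bipartite $\cH$-free graph on $n$ vertices with $\delta(G)=\alpha n\ge\eps n$. Each vertex has at most three neighbours on a shortest odd cycle~$C$, so $|V(C)|\le3/\eps$. By Chernoff's inequality there is an $m\ge6/\eps^2$, computable from~$\eps$, such that if $n\ge m$, then for some $m$-set $S$ each vertex of $S\cup V(C)$ has at least $(\alpha-\eps/2)m$ neighbours in~$S$. The graph $G[S\cup V(C)]$ is non-bipartite and $\cH$-free, and has relative minimum degree at least $\alpha-\eps$. So it suffices to inspect all graphs on at most $m+3/\eps$ vertices.
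\end{proof}

\section{Systems of bounded width}\label{sec:systems}

The point of Lemma~\ref{lem:systems} is that the width stays bounded while $\lambda(\cE)$ approaches~$\beta$. We achieve this with a row of small groups, each of which can borrow from the next.

\begin{proof}[Proof of Lemma~\ref{lem:systems}]
Let $N$ and $m$ be positive integers with $\gamma=N/m\le\frac12$. For $0\le i\le N$ put $m_i=\lceil i/\gamma\rceil$ and $x_i=\gamma m_i-i$. Then $0\le x_i<\gamma$ and $x_0=x_N=0$. Split $[m]$ into the intervals $I_i=\{m_{i-1}+1,\dots,m_i\}$, which have between $2$ and $\lceil1/\gamma\rceil$ elements, and choose a pair $P_i\subseteq I_i$ for each $i\in[N]$. Let $\cE$ consist of
\begin{itemize}
\item all pairs inside $I_i$ other than $P_i$, for $i\in[N]$,
\item the triples $P_i\cup\{v\}$ with $v\in I_{i+1}$, for $i<N$, and
\item the pair $P_N$.
\end{itemize}
An independent set $X$ meets $I_i$ in at most one element, unless $X\cap I_i=P_i$, in which case $i<N$ and $X\cap I_{i+1}=\emptyset$. Hence $|X|\le N$, and $\lambda(\cE)\le\gamma$.

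Conversely, we construct a random independent set $X$ interval by interval, so that $X\cap I_i=P_i$ has probability~$x_i$. If $X\cap I_{i-1}=P_{i-1}$, we let $X\cap I_i$ be empty. The complementary event (the whole space if $i=1$) has probability $1-x_{i-1}$. We split it into a part of probability $x_i$ on which $X\cap I_i=P_i$, and for each $v\in I_i$ a part on which $X\cap I_i=\{v\}$. The latter has probability $\gamma-x_i$ if $v\in P_i$, and $\gamma$ otherwise. This is possible because these probabilities add up to $\gamma|I_i|-x_i=1-x_{i-1}$. Each element lies in $X$ with probability~$\gamma$, so $\lambda(\cE)=\gamma$.

Now let $\cE^j$ arise from $\cE$ by replacing each element by $j$ consecutive clones, and each member by the set of all clones of its elements. An independent set of $\cE^j$ misses at least $m-N$ of the $jm$ clones. On the other hand, we obtain an independent set by taking all clones of the elements of~$X$, and all but one random clone of each other element. Thus $\lambda(\cE^j)=1-(1-\gamma)/j$.

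Choose $j\ge1$ such that $\gamma_0=1-j(1-\beta)$ lies in $(0,\frac12]$, and put $W=2j\lceil2/\gamma_0\rceil$. Let $\cL$ consist of all systems $\cE'$ of width at most $W$ with $\lambda(\cE')+v(\cE')^{-1/2}<\beta$. It is recursively enumerable because $\beta$ is lower semicomputable. For each rational $\gamma\in(\gamma_0/2,\gamma_0)$ it contains $\cE^j$, provided that we write $\gamma=N/m$ with $m$ large. So $\lambda(\cL)=\beta$.
\end{proof}

\section{Two paths can simulate a computation}\label{sec:tapes}

We use the standard description of a computation by a table with local rules. The red path lists the table row by row, and the blue path zigzags between each entry and the one below it.

\begin{proof}[Proof of Lemma~\ref{lem:tapes}]
Encode a system $\cE$ of order $m$ and width at most $W$ by the word $u_1\cdots u_m$ with letters $u_i=\{E-i:E\in\cE,\ \min E=i\}$. These are families of subsets of $\{0,\dots,W\}$, so the alphabet is finite. Take a deterministic one-tape Turing machine that accepts exactly the words encoding members of~$\cL$, never moves to the left of its input, and does not start in the accepting state.

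A \emph{symbol} is a letter of the machine, possibly marked with a state to indicate the position of the head, or the separator~$\#$. Let $f(t,t',t'')$ be the next symbol in a cell that contains $t'$ and whose neighbours contain $t$ and~$t''$. We put $f(t,\#,t'')=\#$, so a head that runs into a separator disappears.

Consider a sequence of symbols $t_1,\dots,t_N$ together with a number $\rho$ with $2\le\rho\le N-2$. The \emph{phase} of position $j$ is $0$ if $j=1$, is $1$ if $2\le j\le\rho$, is $2$ if $j=\rho+1$, is $3$ if $\rho+1<j<N$, and is $4$ if $j=N$. The sequence is \emph{well-formed} if $t_1=t_{\rho+1}=\#$, the symbols $t_2,\dots,t_\rho$ form an initial configuration (a non-empty input word with the initial state on its first letter, possibly followed by blanks), and $t_N$ is marked with the accepting state. A word is accepted if and only if it is the input of a well-formed sequence with
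\begin{equation}\label{eq:run}
t_{j+\rho}=f(t_{j-1},t_j,t_{j+1})\qquad\text{for }2\le j\le N-\rho.
\end{equation}
Indeed, by~\eqref{eq:run} the consecutive blocks of length $\rho$ list the consecutive configurations until the head disappears, and for an accepted word and large $\rho$ it does not disappear before acceptance.

A label in $\Sigma$ consists of a kind, a symbol and a phase. Start labels are those of kind $a$ and phase~$0$, and end labels are those of kind $b$ and phase~$4$. A vertex of kind $b$ and phase $2$ is a \emph{pivot}. The \emph{red path of} a well-formed sequence is $a_1b_1a_2b_2\cdots a_Nb_N$, where $a_j$ and $b_j$ have kinds $a$ and~$b$ and bear the symbol and phase of position~$j$. We forbid the following configurations, each of which amounts to finitely many tapes.
\begin{enumerate}[label={\rm(R\arabic*)}]
\item\label{R1} A red arc whose pair of labels occurs on no arc of the red path of any well-formed sequence.
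\item\label{R2} Two start vertices, two end vertices, two pivots, or a blue arc from a start vertex to a vertex that is not a pivot.
\item\label{R3} A red and a blue directed walk, both of length $2$, with the same first vertex and different last vertices.
\item\label{R4} A red directed path $v_1v_2v_3v_4$ with symbols $t,t',t',t''$ and with $v_2$ of kind~$a$, together with a blue arc from $v_2$ to a vertex whose symbol is not $f(t,t',t'')$.
\end{enumerate}
We also include the test $(F,\{v_{2i}:i\in E\})$ whenever $F$ is a red directed path $v_0v_1\cdots v_{2\ell}$, the vertex $v_0$ has kind~$a$, phase~$1$ and input letter~$u$, and $E\in u$ has maximum~$\ell$.

For~\ref{T2}, let $\cE\in\cL$ and take a well-formed sequence satisfying~\eqref{eq:run} whose input encodes~$\cE$. To its red path add the blue path
\[
a_1\,b_{\rho+1}\,a_2\,b_{\rho+2}\cdots a_{N-\rho}\,b_N .
\]
This tape contains none of \ref{R1}--\ref{R4}. Its constraints are exactly the images of the members of $\cE$ under $\iota(i)=a_{i+1}$.

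For~\ref{T1}, consider a feasible complete tape. Apart from the first and last phase, being well-formed is a condition on consecutive pairs of positions. So by~\ref{R1} a red path from the start vertex to the end vertex is the red path $a_1b_1\cdots a_Nb_N$ of a well-formed sequence. Let $w_1w_2\cdots$ be a blue path from the start vertex to the end vertex. By~\ref{R2} we have $w_1=a_1$ and $w_2=b_{\rho+1}$, and the path ends at~$b_N$. Suppose that $w_{2j-1}=a_j$ and $w_{2j}=b_{\rho+j}$, where $\rho+j<N$. Then $w_{2j+1}$ exists, and by~\ref{R3} it equals $a_{j+1}$. So $w_{2j+2}$ exists, and by~\ref{R3} it equals $b_{\rho+j+1}$. By induction there is a blue arc from $a_j$ to $b_{\rho+j}$ for all $j\le N-\rho$. Now~\ref{R4} gives~\eqref{eq:run}. Hence the input encodes some $\cE\in\cL$, and the tape carries $\cE$ through $\iota(i)=a_{i+1}$.
\end{proof}

\section{Proof of the main technical lemma}\label{sec:main}

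Fix $q\ge3$ and a catalogue~$\cL$. We say that a finite set of tests \emph{encodes} $\cL$ if every feasible structure that is not $q$-colourable carries a member of~$\cL$, every member of $\cL$ governs a structure that is not $q$-colourable, and feasible structures have bounded maximum degree. We construct such a set for three types of structures in turn. All sets of tests and all bounds below are computable from $q$ and~$\cL$.

\subsection*{From tapes to colourings}
A \emph{network} is an oriented graph with labelled vertices. Its colourings are those of the underlying graph.

\begin{lemma}\label{lem:networks}
There is a set of tests on networks that encodes~$\cL$.
\end{lemma}
\begin{proof}
Take $\Sigma$ and the tests from Lemma~\ref{lem:tapes}. Our networks have \emph{hubs}, with labels in~$\Sigma$, \emph{fillers}, with labels in $[q-3]$, and \emph{rim vertices}. A rim vertex is either an \emph{$x$-vertex}, or a \emph{$y$-vertex} bearing a colour (red or blue) and a label from~$\Sigma$. For a network~$D$, let $\tau(D)$ be the following tape on its hubs. It has an arc of colour $\kappa$ from $z$ to $z'\ne z$ if there is a directed path $yxy'$, with $x$ an $x$-vertex, in which $y$ and $y'$ are $y$-vertices of colour $\kappa$ adjacent to $z$ and~$z'$, respectively.

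For each test $(F,T)$ on tapes, we include all tests $(F',T)$ in which $F'$ is a network on at most $|V(F)|+3|E(F)|$ vertices with $F\subseteq\tau(F')$. The resulting constraints of $D$ are exactly the constraints of $\tau(D)$. In addition, we forbid the finitely many minimal violations of the following rules.
\begin{enumerate}[label={\rm(N\arabic*)}]
\item\label{N1} All degrees are at most $2q$. No two hubs are adjacent, and no two fillers with the same label are adjacent.
\item\label{N2} In the rim, all in-degrees and out-degrees are at most~$1$. A $y$-vertex is adjacent to at most one filler of each label, and any hub adjacent to it has the same label from~$\Sigma$.
\item\label{N3} Along directed paths in the rim, no two $y$-vertices are consecutive, and two consecutive $x$-vertices can only be followed by a red $y$-vertex with a start label. Suppose that a $y$-vertex $y$ is followed by an $x$-vertex and then by~$v$. If $y$ does not have an end label, then $v$ is a $y$-vertex of the same colour. If $y$ is red and has an end label, then $v$ is a blue $y$-vertex with a start label.
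\end{enumerate}

Given $\cE\in\cL$, take the tape from~\ref{T2}. Let $z_1,\dots,z_n$ list the vertices of its red path and then those of its blue path, so that no vertex appears more than twice. These are our hubs. Take a directed cycle $x_0y_1x_1\cdots y_nx_nx_0$ as the rim, where $y_i$ has the label of $z_i$ and the colour of the path from which $z_i$ was listed. For each $i$, form a clique from $y_i$, $z_i$ and $q-3$ new fillers with distinct labels, and join it to $x_{i-1}$ and~$x_i$. These edges are oriented arbitrarily. The resulting network $D$ obeys the rules, and $\tau(D)$ is the given tape, so $\cE$ governs~$D$. In a $q$-colouring all $x_i$ would have the same colour, although $x_nx_0$ is an edge.

Conversely, let $D$ be feasible and not $q$-colourable. Passing to a critical subnetwork, we may assume that all degrees are at least~$q$. By~\ref{N1} the hubs and fillers can be coloured with $q-2$ colours. So the rim contains an odd cycle, which is directed by~\ref{N2}. By~\ref{N3} it contains two consecutive $x$-vertices. Starting there, its $y$-vertices are first red, from a start label up to an end label, and then blue, from a start label up to an end label. Each of them has degree at least~$q$, and so by~\ref{N2} is adjacent to a hub with its label. Hence $\tau(D)$ is complete. By~\ref{T1} it carries a member of~$\cL$, and then so does~$D$.
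\end{proof}

\subsection*{Transferring tests}
In the two remaining steps we turn a structure $X$ into a structure $\Phi(X)$ by replacing each edge by a gadget. The vertices of $X$ are called the \emph{terminals} of $\Phi(X)$, and each of the remaining, \emph{inner}, vertices belongs to a single gadget. Suppose that $\cT$ encodes $\cL$ on the old structures. For a constant~$M$, let $\Phi(\cT)$ consist of all tests $(F,T)$, with at most $M$ vertices and no isolated vertex, that have the following property:
\begin{center}
if $X$ is feasible and $\phi$ embeds $F$ in $\Phi(X)$, then $\phi(T)$ contains a constraint of $X$.
\end{center}
This property is decidable, because a counterexample remains one when $X$ is restricted to the at most $|E(F)|$ edges whose gadgets are used. The following facts are immediate. For the second, note that otherwise $(F,\{v\})$ would vacuously be a test.
\begin{enumerate}[label={\rm(P\arabic*)}]
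\item\label{P1} If $\cE$ governs $X$, then $\cE$ governs $\Phi(X)$, with the same~$\iota$.
\item\label{P2} If $Y$ is feasible for $\Phi(\cT)$, then every $F\subseteq Y$ with at most $M$ vertices and no isolated vertex embeds in $\Phi(X)$ for some feasible~$X$.
\end{enumerate}
The degrees in $\Phi(X)$, for feasible~$X$, are bounded by some $\Delta$ that does not depend on~$M$. For large~$M$, any $\Delta+1$ edges through a common vertex are therefore forbidden. Consequently all substructures $F$ used below have an order bounded independently of~$M$, and we choose $M$ larger than this bound.

\subsection*{Removing the labels}

\begin{lemma}\label{lem:rgraphs}
For every $r\ge2$ there is a set of tests on unlabelled $r$-graphs that encodes~$\cL$.
\end{lemma}
\begin{proof}
Let $K$ be the complete $r$-graph on $(r-1)q+1$ vertices, and let $d$ be its degree. Every $q$-colouring of $K$ has a monochromatic edge. A colouring with one class of size $r$ and $q-1$ classes of size $r-1$ has exactly one.

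An \emph{equality block} with ends $u$ and $v$ is obtained from $K$ by deleting all edges that contain both $u$ and~$v$. Its ends have degree $d_1=d(q-1)/q\ge2$. An \emph{inequality block} with ends $u$ and $v$ is obtained from $K$ by replacing $v$, in one edge only, by a new vertex~$u$. The colourings just described show that a colouring of the ends extends to the block precisely when the two colours are equal, respectively different. They also show that every colouring of the ends extends once any edge of the block is deleted.

For $\ell\ge2$, the gadget $Q_\ell$ is a chain of blocks, consecutive ones sharing an end. From its \emph{tail} to its \emph{head}, which are its terminals, it consists of an equality block, an inequality block entered at its new vertex, and $\ell$ equality blocks. It has the following properties.
\begin{enumerate}[label={\rm(Q\arabic*)}]
\item\label{Q1} A colouring of the terminals extends to $Q_\ell$ if and only if the two colours differ. It always extends if an edge is deleted.
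\item\label{Q2} Any two edges are connected by a sequence of edges in which consecutive ones share an inner vertex.
\item\label{Q3} The terminals have degree $d_1$, and inner vertices have degree less than $2d\le qd_1$.
\item\label{Q4} The $Q_\ell$ are pairwise non-isomorphic, and no automorphism exchanges tail and head.
\end{enumerate}
For the last statement, note that the cut vertex nearest to the tail has degree $d_1+1$, while that nearest to the head has degree $2d_1$.

Assign a different $\ell\ge2$ to each ordered pair of network labels, and let $h$ be the largest order of the corresponding gadgets. Let $\Phi(D)$ arise from a network $D$ by replacing each arc by the gadget for its pair of labels, and then dropping all labels. We claim that $\Phi(\cT)$ encodes~$\cL$, where $\cT$ is given by Lemma~\ref{lem:networks}. By~\ref{Q1}, $\Phi(D)$ is $q$-colourable if and only if $D$ is. In view of~\ref{P1}, it remains to show that a feasible $r$-graph $J$ that is not $q$-colourable carries a member of~$\cL$. We may assume that every proper subgraph of $J$ is $q$-colourable.

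Let $e$ be an edge of~$J$, and let $\phi$ be any embedding in some $\Phi(D)$ of a subgraph containing all edges within distance $3h$ of~$e$. One exists by~\ref{P2}. Let $Q$ be the gadget containing $\phi(e)$. Let $J_e$ consist of the edges that can be reached from $e$ through vertices mapped to inner vertices of~$Q$. Then $\phi(J_e)\subseteq Q$, and $J_e$ meets the other edges of $J$ only in preimages of the terminals. If $\phi(J_e)$ missed an edge of~$Q$, then by~\ref{Q1} a colouring of the rest of $J$ would extend to~$J_e$. So $J_e$ is a copy of~$Q$.

The same argument, with the same~$\phi$, applies to every edge at a terminal $v$ of~$J_e$. So all edges at $v$ lie in such copies of gadgets. There are at least $q$ of these copies. Otherwise we could delete them, colour the rest of~$J$, give $v$ a colour not used on their other terminals, and extend by~\ref{Q1}. By~\ref{Q3}, the terminals of $J_e$ are thus precisely its vertices of degree at least $2d$ in~$J$. By~\ref{Q2}, $J_e$ consists of the edges that can be reached from $e$ through vertices of degree less than~$2d$. In particular, $J_e$ does not depend on~$\phi$, and by~\ref{Q4} neither do its direction and its pair of labels.

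All gadgets at a vertex are embedded by a single~$\phi$. So they give this vertex the same label, and their other terminals are distinct. Therefore $J=\Phi(D')$ for a network~$D'$, which is not $q$-colourable. Let $(F_0,T)$ be a copy in $D'$ of a test from~$\cT$, and let $F$ consist of all edges of $J$ within distance $4h$ of $V(F_0)$. By what we have shown, every embedding of $F$ in some $\Phi(D)$ restricts to an embedding of $F_0$ in~$D$. Hence $(F,T)\in\Phi(\cT)$, and every constraint of $D'$ is a constraint of~$J$. So $D'$ is feasible and carries a member of~$\cL$, and then so does~$J$.
\end{proof}

\subsection*{Making the tests bipartite}
Our last gadget is a variant of Tutte's construction~\cite{Des}. To analyse it we use the following theorem of Borodin~\cite{Bor} and of Erd\H{o}s, Rubin and Taylor~\cite{ERT}. If a connected graph cannot be coloured from lists satisfying $|L(v)|\ge\deg(v)$ for all~$v$, then each of its blocks (maximal subgraphs without a cut vertex) is a clique or an odd cycle.

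\begin{proof}[Proof of Lemma~\ref{lem:main}]
If $q=3$, we take the tests constructed in Lemma~\ref{lem:rgraphs} for $r=2$. The triangle required in~\ref{M2} can be found in any inequality block.

Now let $q\ge4$, and let $\cT$ be given by Lemma~\ref{lem:rgraphs} for $r=q-1$. For an $r$-graph~$J$, let $\Phi(J)$ be the graph in which each edge $e$ is replaced by the following gadget. Take two new copies of~$K_q$, match $q-1$ vertices of each to the vertices of~$e$, and join the two unmatched vertices. If $e$ were monochromatic in a $q$-colouring of $\Phi(J)$, then both unmatched vertices would have its colour. So $\chi(\Phi(J))>q$ whenever $J$ is not $q$-colourable. We shall use the following properties of $\Phi(J)$.
\begin{enumerate}[label={\rm(G\arabic*)}]
\item\label{G1} The terminals are independent. Each inner vertex has exactly one neighbour outside its clique, and these neighbours are distinct within a clique.
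\item\label{G2} Every $4$-cycle lies in one of the cliques.
\item\label{G3} The terminals adjacent to a connected set of inner vertices lie in one edge of~$J$.
\end{enumerate}

We keep only those tests of $\Phi(\cT)$ that are as required in~\ref{M4}. Then~\ref{P1} remains true, and~\ref{P2} remains true for bipartite~$F$. Properties \ref{M2}--\ref{M4} follow, and it remains to prove~\ref{M1}. Let $\Gamma$ be feasible with $\chi(\Gamma)>q$. We may assume that $\delta(\Gamma)\ge q$. Call a vertex \emph{low} if its degree is~$q$, and \emph{high} otherwise. A \emph{low clique} is a copy of $K_q$ on low vertices. Note that if $F\subseteq\Gamma$ contains all edges at a high vertex, then every embedding of $F$ in some $\Phi(J)$ maps this vertex to a terminal.

\begin{claim}\label{cl:c4}
Opposite vertices of a $4$-cycle in $\Gamma$ have exactly $q-2$ common neighbours, and every $4$-cycle lies in a low clique.
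\end{claim}
\begin{claimproof}
Let $C=v_1v_2v_3v_4$ be a $4$-cycle. Add to it all edges from $v_1$ and $v_3$ to vertices outside~$C$. The resulting graph is bipartite, so it embeds in some $\Phi(J)$, and by~\ref{G2} the image of $C$ lies in a clique~$K$. Hence $v_1$ has at most $q-3$ neighbours outside~$C$. As $\delta(\Gamma)\ge q$, it has exactly $q-3$, is adjacent to~$v_3$, and is low. These $q-3$ neighbours are mapped onto the other $q-4$ vertices of $K$ and the one neighbour outside~$K$. The same holds for~$v_3$, so by~\ref{G1} the vertices $v_1$ and $v_3$ have exactly $q-2$ common neighbours. Any two of these are opposite on a $4$-cycle, and therefore are adjacent and low.
\end{claimproof}

\begin{claim}\label{cl:neighbour}
Every neighbour of a high vertex lies in a low clique.
\end{claim}
\begin{claimproof}
Suppose that $z$ is high and that its neighbour $u$ lies in no low clique. By Claim~\ref{cl:c4}, neither of them lies on a $4$-cycle. So $u$ has at most one neighbour in $N(z)$, and thus has a set $U$ of $q-2\ge2$ neighbours outside $N(z)\cup\{z\}$. Take distinct $v,v'\in U$. Each has no neighbour in $N(z)\setminus\{u\}$ and at most one in $N(u)$. So each has $q-2$ neighbours outside $N(z)\cup N(u)$, and these two sets are disjoint.

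The edges at~$z$, the edges from $u$ to~$U$, and the edges from $v$ and $v'$ to these two sets form a tree. Embed it in some $\Phi(J)$. Then $z$ is mapped to a terminal, so by~\ref{G1} the set $U\cup\{u\}$ is mapped into one clique. So are at least $q-3$ further neighbours of each of $v$ and~$v'$. This is impossible, because $(q-1)+2(q-3)>q$.
\end{claimproof}

By Claim~\ref{cl:c4}, no two vertices have $q-1$ common neighbours. So $\Gamma$ contains no $K_{q+1}$, and the low cliques are disjoint, since two intersecting ones would share $q-1$ vertices. A high vertex lies on no $4$-cycle, so it has at most one neighbour in each low clique. By Claim~\ref{cl:neighbour}, the high vertices are independent and have disjoint neighbourhoods. Moreover, no low clique has $q$ high neighbours. Otherwise, a spanning star of the clique and all edges at these neighbours would form a tree that embeds in no $\Phi(J)$, by~\ref{G1} and~\ref{G3}.

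Let $J'$ be the $r$-graph on the high vertices in which a set of $r=q-1$ vertices is an edge if it is the set of high neighbours of a low clique.

\begin{claim}\label{cl:notcol}
$J'$ is not $q$-colourable.
\end{claim}
\begin{claimproof}
We show that a proper colouring of $J'$ would extend to each component $C$ of the graph induced by the low vertices. Let $L(v)$ be the set of colours not used on a high neighbour of~$v$, so that $|L(v)|=\deg_C(v)\ge q-1\ge3$. By the theorem quoted above, we may assume that all blocks of $C$ are cliques or odd cycles. A block containing at most one cut vertex of $C$ is then a low clique. At least $q-1$ of its vertices are not cut vertices and hence have high neighbours, and these neighbours form an edge of~$J'$. This edge is not monochromatic. So there are adjacent vertices $u,v$ with $L(u)\not\subseteq L(v)$ such that $C-u$ is connected. Colour $u$ from $L(u)\setminus L(v)$, and then colour $C-u$ greedily in order of decreasing distance from $v$ in $C-u$.
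\end{claimproof}

Finally, let $(F_0,T)$ be a copy in $J'$ of a test from~$\cT$. For each edge of $F_0$ choose a low clique defining it, and take the spanning star of this clique that is centred at the vertex without a high neighbour. Let $F\subseteq\Gamma$ consist of these stars and of all edges at $V(F_0)$. Then $F$ is bipartite, and one class consists of $V(F_0)$ and the centres of the stars.

Any embedding of $F$ in some $\Phi(J)$ maps $V(F_0)$ to terminals, and therefore maps the leaves of the stars to inner vertices. An inner vertex is adjacent to at most one terminal, so the centres are mapped to inner vertices as well. By~\ref{G3}, the embedding restricts to an embedding of $F_0$ in~$J$. Hence $(F,T)$ is one of our tests, and every constraint of $J'$ is a constraint of~$\Gamma$. In particular, $J'$ is feasible. By Claim~\ref{cl:notcol} it carries a member of~$\cL$, and then so does~$\Gamma$.
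\end{proof}

\end{document}
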